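# A Closed Manifold with a $C^3$ but No $C^4$ Metric of Non-Positive Curvature

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

### 1.1 Why this Problem?

Sectional curvature is defined for every Riemannian metric of class $C^2$. A closed manifold with a negatively curved $C^2$ metric also has a smooth one, since the condition is open and the metric can be mollified. This argument fails for non-positive curvature, where mollification may give a flat plane a small positive curvature. We are left with the following case of the **Riemannian smoothing problem** (Davis, Januszkiewicz and Lafont, 2012), which, as far as we know, was open.

> If a closed manifold has a $C^2$ metric with $\sec\le0$, does it have a $C^\infty$ metric with $\sec\le 0$?

We show that the answer is no. We write $C^{3,1}$ for metrics with Lipschitz third derivatives.

**Theorem 1.1.** *For every sufficiently large $n$ there is a closed smooth $n$-manifold $M$ such that:*

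1. *$M$ has a Riemannian metric of class $C^{3,1}$ with $\sec\le0$.*
2. *No closed manifold with fundamental group $\pi_1M$ has a Riemannian metric of class $C^4$ with $\sec\le0$.*

### 1.2 Previous Work

**Singular metrics.** Closed locally CAT(0) manifolds with no smooth metric of non-positive curvature were constructed in dimensions at least five by Davis and Januszkiewicz (1991), and in dimension four by Davis, Januszkiewicz and Lafont (2012). The result closest to ours is that of Stadler (2015), who solved an exercise of Gromov (Ballmann, Gromov and Schroeder, 1985) on branched covers of a product of surfaces. There too, the fundamental group forces a pattern of totally geodesic submanifolds that no smooth metric can realise. For recent work on such covers, see Cho et al. (2026). The CAT(0) metrics in all these examples are polyhedral or have cone singularities.

**Approximation.** Metrics of bounded curvature can be smoothed with an arbitrarily small loss in the curvature bounds (Berestovskii and Nikolaev, 1993). Theorem 1.1 shows that the loss can be unavoidable even when the curvature tensor is continuously differentiable.

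**Analytic metrics.** The graph manifolds of Gromov (1978) have smooth metrics of non-positive curvature but no analytic ones. That obstruction is unique continuation, which does not distinguish between finite classes of differentiability.

### 1.3 Contributions and Outline

Our obstruction lies in the second covariant derivative of the curvature at a single point. The Taylor polynomial of a $C^4$ metric with a large finite symmetry group has continuous symmetries. A $C^{3,1}$ metric need not inherit them.

**Proof strategy.**

1. Find a finite group and two fixed planes, one hyperbolic and one flat, that force positive curvature on any invariant $C^4$ metric (Section 3).
2. Realise this configuration by a $C^{3,1}$ metric with $\sec\le0$ (Section 4).
3. Extend the planes to rigid closed manifolds and place these in a closed manifold $M$ (Section 5).
4. Recover the configuration from $\pi_1M$ (Section 6).

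The main external inputs are Ontaneda's Riemannian hyperbolisation (Theorem 5.2) and Monod's superrigidity (Theorem 6.1).

## 2 Conventions and Notation

In this section, we collect the formulas used throughout. The letters $c,C$ denote positive constants that may change from line to line. A superscript group or group element denotes its fixed set.

**Curvature in coordinates.** For a metric $g$ on an open subset of Euclidean space, we set $\mathcal R_g(x,\sigma)=R_x(u,v,v,u)$, where $u,v$ is a Euclidean orthonormal basis of the plane $\sigma$. This has the sign of $\sec(\sigma)$. Its linearisation at the Euclidean metric is
$$\mathcal L(h)(x,\sigma)=\partial_u\partial_vh(u,v)-\tfrac12\partial_u^2h(v,v)-\tfrac12\partial_v^2h(u,u),$$
which depends only on the restriction of $h$ to the affine plane $x+\sigma$.

**Conformal changes.** For $\tilde g=e^{2\varphi}g$ we have
$$e^{2\varphi}\sec_{\tilde g}(\sigma)=\sec_g(\sigma)-\operatorname{tr}_\sigma\operatorname{Hess}\varphi-\big(|d\varphi|^2-|d\varphi|_\sigma|^2\big).\tag{2.1}$$
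In particular, convex functions $\varphi$ preserve $\sec\le0$. The second fundamental form for $\tilde g$ of a regular level set of $\varphi$ is a positive multiple of the restriction of $\operatorname{Hess}\varphi+|d\varphi|^2g$.

**Warped products.** The curvature operator of $g_B+a^2g_{S^3}$ is the direct sum of that of $g_B$, of $-a^{-1}\operatorname{Hess}a\otimes\mathrm{Id}$ on mixed bivectors, and of $(1-|da|^2)/a^2$ on bivectors of the fibre (Bishop and O'Neill, 1969).

**Fixed sets.** Let $f$ be a $C^{1,1}$ function invariant under a compact group of isometries, and let $Z$ be a component of the fixed set. The gradient of $f$ is tangent to $Z$ along $Z$. Taylor's formula along normal geodesics then gives, on compact sets,
$$f\le0\text{ on }Z\quad\Longrightarrow\quad f\le C\|f\|_{C^{1,1}}\,d(\cdot,Z)^2.\tag{2.2}$$

We also need a version of Finsler's lemma on quadratic forms.

**Lemma 2.1 (Domination).** *Let $\mathcal A\subset\mathcal B$ be non-empty closed subsets of a closed Riemannian manifold. Let $p,q$ be smooth functions with $dp=0$ on $\mathcal A$, with $p\le-c\,d(\cdot,\mathcal A)^2$ on $\mathcal B$, and with $q\le-c\,d(\cdot,\mathcal B)^2$ everywhere. Then $p+\nu q\le-\frac c4d(\cdot,\mathcal A)^2$ for all large $\nu$.*

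*Proof.* Given $x$, take a nearest point $y\in\mathcal B$, and put $\delta=d(x,y)$ and $\beta=d(y,\mathcal A)$. Since $|dp_y|\le C\beta$,
$$(p+\nu q)(x)\le-c\beta^2+C\beta\delta+(C-c\nu)\delta^2\le-\tfrac c2(\beta^2+\delta^2).\qquad\square$$

## 3 A Local Obstruction

In this section, we describe the configuration and show that no $C^4$ metric of non-positive curvature realises it.

### 3.1 A finite group

Consider the groups of unit quaternions $\mathsf Q=\langle e^{\pi i/3},j\rangle$, of order $12$, and $\mathsf T\subset\mathsf O$, the binary tetrahedral and binary octahedral groups. Let $e_0,e_1\in\mathbb R^2$ be the unit vectors at angles $0$ and $\pi/8$. The reflections $m_0,m_1$ that fix them generate a dihedral group $\mathsf D$ of order $16$.

Let $F$ be the image of $\mathsf Q\times\mathsf T\times\mathsf D$ acting on $V=\mathbb H\otimes\mathbb R^2=\mathbb H^2$ by
$$(l,q,m)(x\otimes e)=lxq^{-1}\otimes me.$$
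It contains $\iota=-\mathrm{Id}$. Put $\omega=e^{2\pi i/3}$ and $\omega'=(-1+i+j+k)/2$, and write also $\omega$ for $(\omega,1,1)\in F$.

For conjugate non-real unit quaternions $l,q$, the set $\Pi(l,q)=\{x\in\mathbb H: lx=xq\}$ is a plane of the form $\operatorname{span}(x,lx)$. The subgroups
$$H_0=\langle(\omega,\omega',1),m_0\rangle,\qquad H_1=\langle(j,j,1),m_1\rangle$$
have fixed spaces
$$S_0=\Pi(\omega,\omega')\otimes e_0,\qquad S_1=\Pi(j,j)\otimes e_1.$$

**Lemma 3.1 (The planes).**

1. *Right multiplication by $\mathsf O$ preserves the $\mathsf Q\times\mathsf T$-orbits of $\Pi(\omega,\omega')$ and of $\Pi(j,j)$.*
2. *Distinct planes among the $F$-translates of $S_0$ and $S_1$ meet only at $0$.*
3. *The stabilisers of $S_0$ and $S_1$ act on them by rotations through multiples of $\pi/3$ and $\pi/2$, respectively.*

*Proof.* Given the real part of $l$, the plane $\Pi(l,q)$ determines $(l,q)$ up to simultaneous inversion. The group $\mathsf Q\times\mathsf T$ acts on these pairs by conjugation.

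The elements of order $3$ form one conjugacy class in $\mathsf Q$, and two classes in $\mathsf T$ exchanged by inversion. The elements of order $4$ form one class in $\mathsf T$, and two classes in $\mathsf Q$ exchanged by inversion. Hence the two orbits consist of all $\Pi(l,q)$ with $l\in\mathsf Q$ and $q\in\mathsf T$ of order $3$, respectively $4$. As $\mathsf O$ normalises $\mathsf T$, this gives 1.

It also shows that an element stabilising one of these planes centralises its pair $(l,q)$. The centralisers of $l$ and $q$ are cyclic of order $6$, respectively $4$. This gives 3.

The lines $\mathbb Re_0$ and $\mathbb Re_1$ lie in different $\mathsf D$-orbits, so it suffices to prove 2 within each of the two orbits in $\mathbb H$. The planes of the first are complex lines. If two planes $\Pi(l,q),\Pi(l',q')$ of the second share a non-zero vector, then $\langle l,l'\rangle=\langle q,q'\rangle$. The left side lies in $\{\pm\frac12,\pm1\}$ and the right side in $\{0,\pm1\}$. Thus $(l',q')=\pm(l,q)$, and the planes agree. $\square$

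We call a representation of $F$ **standard** if it is $\mathbb H\otimes\mathbb R^2$ as above, with $\mathsf D$ acting through either of its two faithful plane representations. In both cases $m_0,m_1$ act as reflections, and $S_0,S_1$ are given by the same formulas, with $e_0,e_1$ unit vectors that they fix.

**Lemma 3.2 (Small representations).** *A non-zero real representation of $F$ on which $\iota=-1$ has dimension at least $8$. If it has dimension $8$ and $\omega$ acts non-trivially, it is standard.*

*Proof.* Each complex constituent is a tensor product of irreducible representations of $\mathsf Q,\mathsf T,\mathsf D$ on which $-1$ acts as $-1$. The possible factors are as follows.

- For $\mathsf Q$: the natural two-dimensional representation, and two non-real characters that are trivial on $\omega$.
- For $\mathsf T$: the natural two-dimensional representation, and its two twists, which are not self-conjugate.
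- For $\mathsf D$: the two faithful plane representations.

The products have dimension $4$ or $8$. Those of dimension $4$ are not self-conjugate, and $\omega$ acts trivially on them. The self-conjugate ones of dimension $8$ are the standard ones. $\square$

### 3.2 The fourth order term

**Proposition 3.3 (Local obstruction).** *Let $g$ be an $F$-invariant $C^4$ metric near the origin of a standard representation. If $S_0$ has constant curvature $-\kappa<0$ and $S_1$ is flat, then $g$ has a plane of positive curvature.*

*Proof.* Suppose that $\sec\le0$. Since $\iota\in F$, the Taylor polynomial of degree $4$ of $g$ has only even terms. Evaluated at $x$ on $(v,v)$, it is a polynomial of degree at most $6$ in $(x,v)$. It is invariant under a rotation of order $8$ of the factor $\mathbb R^2$, and hence under all of $\mathrm{SO}(2)$.

Consequently, the metrics $g_0,g_1$ induced on $\mathbb H\otimes e_0$ and $\mathbb H\otimes e_1$, both regarded as metrics on $\mathbb H$, have the same Taylor polynomial $\gamma_0+\gamma_2+\gamma_4$. They are $\mathsf Q\times\mathsf T$-invariant. They have $\sec\le0$, because the two subspaces are fixed sets of isometries.

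A non-constant binary form invariant under $\mathsf T$ has degree at least $6$, and one invariant under $\mathsf O$ has degree at least $8$. Therefore $\gamma_0$ and $\gamma_2$ are invariant under right multiplication by $\mathrm{Sp}(1)$. If $q\in\mathsf O\setminus\mathsf T$ acts on the right, so is
$$\bar\gamma=\gamma_0+\gamma_2+\tfrac12(\gamma_4+q^*\gamma_4).$$

With $\gamma_0,\gamma_2$ fixed, the $2$-jet of the curvature at $0$ is an affine function of $\gamma_4$. This holds both on $\mathbb H$ and for the metrics induced on linear planes. Hence
$$\mathcal R_{\bar\gamma}=\tfrac12(\mathcal R_{g_0}+\mathcal R_{q^*g_0})+o(|x|^2)\le o(|x|^2).\tag{3.1}$$
Moreover, by Lemma 3.1(1), the planes $\Pi(\omega,\omega')$ and $\Pi(j,j)$ have curvatures $-\kappa+O(|x|^4)$ and $O(|x|^4)$ for $\bar\gamma$.

Let $\theta_1,\theta_2,\theta_3$ be the coframe of $S^3$ dual to $ix,jx,kx$. Under conjugation by $\mathsf Q$, the spaces $\mathbb R$, $\mathbb Ri$ and $\operatorname{span}(j,k)$ are irreducible and pairwise inequivalent. Thus, with $t$ the arc length along rays,
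$$\bar\gamma=dt^2+f_1(t)^2\theta_1^2+f_2(t)^2(\theta_2^2+\theta_3^2).$$
The two planes have curvatures $-f_1''/f_1$ and $-f_2''/f_2$. Solving these Jacobi equations gives
$$f_1=t+\tfrac{\kappa}{6}t^3+\tfrac{\kappa^2}{120}t^5+O(t^7),\qquad f_2=t+O(t^7).$$
The distance spheres are Berger spheres, and the Gauss equation gives
$$\sec(ix,jx)=\frac{f_1^2}{f_2^4}-\frac{f_1'f_2'}{f_1f_2}
=\Big(\frac1{t^2}+\frac\kappa3+\frac{2\kappa^2t^2}{45}\Big)-\Big(\frac1{t^2}+\frac\kappa3-\frac{\kappa^2t^2}{45}\Big)+O(t^4).$$
This equals $\kappa^2t^2/15+O(t^4)$, contradicting (3.1). $\square$

## 4 A Local Model of Class $C^{3,1}$

The positive curvature found above can be removed by increasing either $f_1$ or $f_2$. In this section, we increase $f_2$ on $\mathbb H\otimes e_0$ and $f_1$ on $\mathbb H\otimes e_1$. The correction is homogeneous of degree four, but it is not a polynomial.

On $V$, put $r=|x|$ and
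$$h_1=\langle ix,dx\rangle^2,\qquad h_2=\langle jx,dx\rangle^2+\langle kx,dx\rangle^2,\qquad h_3=r^2|dx|^2-\langle x,dx\rangle^2-h_1-h_2.$$
For $x=(x_1,x_2)\neq0$, define
$$\tau(x)=\operatorname{Re}\zeta^4,\qquad \zeta=\big(|x_1|^2-|x_2|^2+2i\langle x_1,x_2\rangle\big)/r^2\in\mathbb C .$$
The function $\tau$ is invariant under $\mathsf D$ and under left and right multiplication by unit quaternions. On the sphere $S^4$ of lines $\mathbb Hx$, the map $\zeta$ is the projection onto two coordinates. Hence $|\tau|\le1$, and $\tau=1$ on $\mathbb H\otimes e_0$. The value $-1$ is attained exactly on the $\mathsf D$-translates of $\mathbb H\otimes e_1$, which are non-degenerate minima in $S^4$.

**Proposition 4.1 (Local model).** *For suitable $\mu,\nu>0$, the $F$-invariant metric*
$$g_V=|dx|^2+\frac{\sinh^2r-r^2}{r^4}(h_1+h_3)+\mu r^2\big((1-\tau)h_1+(1+\tau)h_2\big)+\nu r^2h_3$$
*is of class $C^{3,1}$ and has $\sec\le0$ near $0$. It induces $dr^2+\sinh^2r\,d\theta^2$ on $S_0$ and the Euclidean metric on $S_1$.*

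*Proof.* The only non-analytic term is homogeneous of degree $4$ and smooth away from $0$, so $g_V$ is $C^{3,1}$. On $S_0$ we have $h_2=h_3=0$ and $\tau=1$. On $S_1$ we have $h_1=h_3=0$ and $\tau=-1$. This gives the induced metrics.

For $(x,\sigma)\in S^7\times\operatorname{Gr}_2(V)$, expand
$$\mathcal R_{g_V}(rx,\sigma)=R_0+r^2(R_2+\mu P_1+\nu P_2)+r^4R_4.\tag{4.1}$$
Here $P_1=\mathcal L\big(r^2((1-\tau)h_1+(1+\tau)h_2)\big)$ and $P_2=\mathcal L(r^2h_3)$. The functions $R_0,R_2$ do not depend on $\mu,\nu$, and $R_4$ is smooth in $(r,x,\sigma)$ up to $r=0$.

We have $\mathcal L(r^2|dx|^2-\langle x,dx\rangle^2)=-3$ and $\mathcal L(\langle jx,dx\rangle^2)=-3\langle ju,v\rangle^2$. Therefore
$$R_0=-1+\langle ju,v\rangle^2+\langle ku,v\rangle^2\le-c\,d(\sigma,\mathcal Z)^2,$$
where $\mathcal Z$ is the compact manifold of planes $\operatorname{span}(u,lu)$ with $l$ a unit vector in $\operatorname{span}(j,k)$. Let
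$$\mathcal B=\{(x,\sigma)\in S^7\times\mathcal Z:\sigma\subset\mathbb Hx\},\qquad
\mathcal A=\{(x,\sigma)\in\mathcal B: x\in\sigma,\ \tau(x)=-1\}.$$

**Vanishing on $\mathcal A$.** A plane occurring in $\mathcal A$ has the form $\sigma=\operatorname{span}(y,ly)\otimes e$. It is the common fixed space of a reflection in $\mathsf D$ and of $x\mapsto lx(y^{-1}ly)^{-1}$. Both are isometries of $g_V$ for all $\mu,\nu$, and the metric on $\sigma$ is Euclidean. The set $\sigma\times\{\sigma\}$ is a component of their fixed set in $V\times\operatorname{Gr}_2(V)$, so $\mathcal R_{g_V}$ and its differential vanish there. Hence $R_0,R_2,P_1,P_2,R_4$ vanish on $\mathcal A$ together with their differentials.

**The term $P_1$ on $\mathcal B$.** Here $\mathbb Hx=\sigma\oplus i\sigma$ orthogonally, and $\tau$ is constant on $\mathbb Hx$. Write $x=y+iw$ with $y,w\in\sigma$. On $x+\sigma$ the vector $w$ is constant, and
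$$h_1=\langle w,dy\rangle^2,\qquad h_2=(y\wedge dy)^2+(w\wedge dy)^2.$$
It follows that $\mathcal L(r^2h_1)=-|w|^2$ and $\mathcal L(r^2h_2)=-4|w|^2-10|y|^2$. As $|y|^2+|w|^2=1$,
$$P_1\le-2|w|^2-3(1+\tau)\le-c\,d(\cdot,\mathcal A)^2\qquad\text{on }\mathcal B.$$
For the last inequality, first move $x$ into $\sigma$, at a cost $O(|w|)$. Then move $\mathbb Hx$ to a minimum of $\tau$ by an element of $\mathrm{Sp}(2)$, at a cost $O(\sqrt{1+\tau})$.

**The term $P_2$ on $S^7\times\mathcal Z$.** Let $x^\perp$ be the component of $x$ orthogonal to the quaternionic line containing $\sigma$. It is constant on $x+\sigma$, where $h_3=|x^\perp|^2|dx|^2$. Thus
$$P_2=-2|x^\perp|^2\le-c\,d(\cdot,\mathcal B)^2.$$

**Choice of constants.** Choose $\mu$ so that $R_2+\mu P_1\le-d(\cdot,\mathcal A)^2$ on $\mathcal B$. By Lemma 2.1, choose $\nu$ so that $p=R_2+\mu P_1+\nu P_2\le-c\,d(\cdot,\mathcal A)^2$ on $S^7\times\mathcal Z$. Applying the lemma again gives $p+r^{-2}R_0\le-c\,d(\cdot,\mathcal A)^2$ everywhere, for all small $r$. Since $|R_4|\le C\,d(\cdot,\mathcal A)^2$, the expression (4.1) is non-positive for small $r$. $\square$

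## 5 From the Local Model to a Closed Manifold

The fundamental group of a surface cannot force its curvature to be a negative constant, but a lattice of higher rank can. For this reason, we work with two copies of the model.

### 5.1 Rigid pieces

Let $U=V\oplus V$, let $s$ exchange the summands, and let $G=F\times\langle s\rangle$, with $F$ acting diagonally. Let $\mathcal E$ be the set of $G$-translates of $E_0=S_0\oplus S_0$ and $E_1=S_1\oplus S_1$. These are four-dimensional fixed spaces of subgroups of $G$, and they meet pairwise only at $0$.

Consider the quadratic form $x^2+xy+y^2-2z^2$ over $\mathbb Q(\sqrt{17})$. It is anisotropic, because this field embeds in $\mathbb Q_2$, where $x^2+xy+y^2$ has even valuation for $(x,y)\neq0$. Let $\Gamma$ consist of its integral automorphisms that are congruent to $1$ modulo $3$ and lie in the identity component at both real places. This is a torsion-free irreducible uniform lattice in $\mathrm{SO}^\circ(2,1)^2$. Put
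$$X_0=\Gamma\backslash(\mathbf H^2\times\mathbf H^2),\qquad X_1=\mathbb R^4/\mathbb Z^4,$$
where $\mathbf H^2$ is the hyperbolic plane.

The rotation of order $6$ in the variables $x,y$ normalises $\Gamma$. So does the exchange of the factors, which acts by Galois conjugation. Both fix a point $(o,o)$. By Lemma 3.1(3), the stabiliser of $E_0$ in $G$ therefore acts on $X_0$, through its action on $E_0$, with a fixed point whose tangent representation is $E_0$. The same holds for $E_1$ and $X_1$.

Translating by $G$ gives a pointed manifold $X_E$ for each $E\in\mathcal E$. Its metric in normal coordinates is the restriction of $g_V\oplus g_V$ to $E$.

### 5.2 A convex thickening

**Proposition 5.1 (Thickening).** *There is a compact connected smooth $G$-manifold $N$ of dimension $16$, with an invariant $C^{3,1}$ metric of $\sec\le0$, such that:*

1. *Rescaled copies of the $X_E$ embed in $N$, equivariantly and totally geodesically, through a common $G$-fixed base point.*
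2. *The metric is smooth near $\partial N$, and $\partial N$ is strictly convex.*
3. *$\partial N$ is connected, and $\pi_1\partial N\to\pi_1N$ is an isomorphism.*

*Proof.* We first construct a metric in which all the $E$ are flat, and then perturb it.

Write $r=|x|$ on $U$. Let $Z$ be the set of pairs $(x,\sigma)$ with $x\in E$ and $\sigma\subset E$ for some $E\in\mathcal E$. Let $D(x,\sigma)$ be the distance from $(x/r,\sigma)$ to $Z$ within $S^{15}\times\operatorname{Gr}_2(U)$. The estimate (2.2) applies to $Z$ and $G$-invariant functions.

Let $\rho$ be the distance in $S^{15}$ to the union of the spheres $E\cap S^{15}$. Fix a small $\rho_0$, so that on $\rho\le2\rho_0$ we have $\cos\rho\ge\frac12$ and
$$g_{S^{15}}=d\rho^2+\sin^2\rho\,g_{S^{11}}+\cos^2\rho\,g_{S^3}.$$
Fix a smooth function $\psi(\rho)$ that equals $\rho^2$ near $0$, is positive for $\rho>0$, and equals $1$ for $\rho\ge\rho_0$. Fix also a cut-off $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We choose constants in the order $\ell,r_1,\varepsilon,R,\lambda$.

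**Step 1: Separating the subspaces.** For a large integer $\ell$, put
$$w=r^\ell,\qquad b=r+w,\qquad A=\psi\cos\rho,\qquad a=r\cos\rho+Aw,$$
$$g_1=dr^2+b^2(d\rho^2+\sin^2\rho\,g_{S^{11}})+a^2g_{S^3}.$$
For $\rho\ge\rho_0$ this is $dr^2+b^2g_{S^{15}}$, which defines $g_1$ on the rest of $U$. It is Euclidean on each $E$.

Regard $g_1$ as a warped product with fibre $S^3$. The curvature operator of the base has eigenvalues $-w''/b$ and $-(b'^2-1)/b^2$, as does that of $dr^2+b^2g_{S^{15}}$. In an orthonormal frame, the $(r,\rho)$ block of $\operatorname{Hess}a$ has entries
$$\mathsf H_{rr}=Aw'',\qquad \mathsf H_{r\rho}=(A'+\sin\rho)\frac{(\ell-1)w}{b^2},$$
$$\mathsf H_{\rho\rho}=\frac{-r\cos\rho+A''w+bb'(\cos\rho+Aw')}{b^2}.$$
The remaining block is scalar, and is given by $\mathsf H_{\rho\rho}$ with $A'\cot\rho$ in place of $A''$. Since $bw'\ge\ell w$, both of these last entries are at least $w'/4b$ for large $\ell$.

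We have $A'^2+\sin^2\rho\le CA$, with $C$ independent of $\ell$. Hence
$$\mathsf H_{r\rho}^2\le\frac{CA\ell^2w^2}{b^4},\qquad \mathsf H_{rr}\mathsf H_{\rho\rho}\ge\frac{A\ell^2(\ell-1)w^2}{4b^4}.$$
For large $\ell$, the form $\operatorname{Hess}a$ is thus at least half of its diagonal. Similarly,
$$|da|^2=(\cos\rho+Aw')^2+\big(\sin\rho-(A'+\sin\rho)\tfrac wb\big)^2\ge1+(\ell-C)\frac{Aw}{r}.$$
Fix $\ell\ge6$ large enough for these estimates, with $\ell>C$.

On any bounded range of $r$, the curvature operator is now at most $-cr^{\ell-3}$ times the form that equals $\rho^2$ on $\Lambda^2(\mathbb R\partial_r\oplus TS^3)$ and $1$ on its complement. The space $\mathbb R\partial_r\oplus TS^3$ is within $O(\rho)$ of $E$. Therefore, on every bounded range of $r$,
$$\mathcal R_{g_1}\le-c\,r^{\ell-3}D^2.\tag{5.1}$$

**Step 2: A convex function.** We claim that $r^{2\ell}\psi$ is convex for $g_1$ on $r\ge r_1$, for some $r_1\ge2$. As $r\to\infty$, the $(r,\rho)$ block of its Hessian is
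$$\begin{pmatrix}2\ell(2\ell-1)r^{2\ell-2}\psi&(\ell+o(1))r^{\ell-1}\psi'\\(\ell+o(1))r^{\ell-1}\psi'&(1+o(1))\psi''+(2\ell^2+o(1))r^{2\ell-2}\psi\end{pmatrix}.$$
Where $\psi=\rho^2$, this is positive semidefinite because $4\ell(2\ell-1)>4\ell^2$. Elsewhere $\psi\ge c$, and the diagonal dominates.

The $S^{11}$ block is the last entry with $\psi'\cot\rho$ in place of $\psi''$, so it is positive. The $S^3$ block is
$$a^{-1}\big(2\ell r^{2\ell-1}\psi\,\partial_ra+(1+o(1))\psi'\,\partial_\rho a\big).$$
It is non-negative for large $r$, as $\partial_ra\ge\frac12$ and $|\psi'\partial_\rho a|\le Cb\psi$. This proves the claim.

Put $\varphi=\varepsilon r^{2\ell}\psi$. The function $\operatorname{tr}_\sigma\operatorname{Hess}\varphi$ vanishes on $Z$. By (2.2), its absolute value is at most $C\varepsilon r^{2\ell-2}D^2$ on $r\le r_1$. Fix $\varepsilon$ so small that this term is absorbed by (5.1), and that $\varphi<1$ on $r\le r_1$. By (2.1), the metric $e^{2\varphi}g_1$ then satisfies (5.1) on every bounded range of $r$, and $\{\varphi=1\}$ is strictly convex for it.

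**Step 3: Straightening the ends.** For large $R$, the set $\{\varphi\le1,\ r\ge R\}$ lies where $\psi=\rho^2$. Near each $E$, use the coordinates $y=r\xi\in E$ and $z=r^\ell\rho\,\vartheta\in E^\perp$, with $\xi\in S^3$ and $\vartheta\in S^{11}$. Then $\varphi=\varepsilon|z|^2$. On $\Omega=\{\varphi\le1,\ r\le3R\}$, define
$$g_1'=\chi(r/R)\,g_1+(1-\chi(r/R))(|dy|^2+|dz|^2),\qquad g_2=e^{2\varphi}g_1'.$$

To study $r\ge R$, divide all lengths and both coordinates by $R$. As $R\to\infty$, the rescaled $g_1$ converges smoothly on $1\le|y|\le3$, $|z|\le1$ to $|dy|^2+|dz-\ell z\,dr/r|^2$. The constants in the following estimates for $g_1'$ are therefore independent of $R$.

In the new coordinates $\varphi=\beta|z|^2$, with $\beta=\varepsilon R^2$. Put $\alpha^2=\operatorname{tr}_\sigma|dz|^2$. As $\{z=0\}$ is a flat fixed set,
$$\sec(\sigma)\le C(\alpha^2+|z|^2),\qquad\operatorname{tr}_\sigma\operatorname{Hess}\varphi\ge\beta(\alpha^2-C|z|^2),$$
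$$|d\varphi|^2-|d\varphi|_\sigma|^2\ge\beta^2|z|^2\max\{c-4\alpha^2,0\}.$$
If $\alpha^2\le c/8$, the right side of (2.1) is at most
$$(C-\beta)\alpha^2+(C+C\beta-c\beta^2/2)|z|^2.$$
Otherwise it is at most $C-c\beta/8$, because $\beta|z|^2\le1$. In both cases it is at most $-(\alpha^2+|z|^2)$ for large $R$. Moreover, on $\{\varphi=1\}$,
$$\operatorname{Hess}\varphi+|d\varphi|^2g_1'\ge(c\beta-C\sqrt\beta)\,g_1'>0.$$
Fix such an $R$ and undo the rescaling. The metric $g_2$ satisfies (5.1) on $\Omega$, and $\{\varphi=1\}$ is strictly convex.

**Step 4: Inserting the model.** Let $|dx|^2+k_\lambda$ be the metric $g_V\oplus g_V$ magnified by $1/\lambda$, so that its coefficients at $x$ are those of $g_V\oplus g_V$ at $\lambda x$. For small $\lambda$ it has $\sec\le0$ on $r\le3R$. There $|\partial^jk_\lambda|\le C\lambda^2r^{2-j}$ almost everywhere, for $j\le4$. Define
$$g=g_2+\chi(r)k_\lambda+(1-\chi(r))\,\chi(\rho/\rho_0)\,e^{2\varphi}\,y^*(k_\lambda|_E).$$
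This metric is $G$-invariant, of class $C^{3,1}$, and smooth for $r>2$. On each $E$ it induces the metric of $\lambda^{-1}X_E$.

On $r\le1$, write $g_2=|dx|^2+h$, where $|\partial^jh|\le Cr^{\ell-1-j}$. Consider
$$\mathcal R_g-\mathcal R_{g_2}-\mathcal R_{|dx|^2+k_\lambda}.$$
It vanishes on $Z$, since each $E$ is totally geodesic for all three metrics and $h|_E=0$. It is also a smooth function of the $2$-jets of $h$ and $k_\lambda$ that vanishes when either jet does. By scaling, its $C^{1,1}$ norm on $S^{15}\times\operatorname{Gr}_2(U)$ at radius $r$ is at most $Cr^{-2}\cdot r^{\ell-1}\cdot\lambda^2r^2$. Thus (2.2) gives
$$\mathcal R_g\le(-c+C\lambda^2)\,r^{\ell-3}D^2.$$

On $1\le r\le3R$, the difference $\mathcal R_g-\mathcal R_{g_2}$ is $O(\lambda^2)$ in $C^{1,1}$ and non-positive on $Z$, so the same bound holds. For small $\lambda$, we conclude that $\sec\le0$ on $\Omega$ and that $\{\varphi=1\}$ remains strictly convex. We also take $\lambda$ so small that each $\lambda^{-1}X_E$ has injectivity radius greater than $3R$.

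For $r\ge2R$, the metric is
$$g=e^{2\varepsilon|z|^2}\big(g_{\lambda^{-1}X_E}+|dz|^2\big).$$
We form $N$ by attaching $(\lambda^{-1}X_E\setminus B_{2R})\times\{\varepsilon|z|^2\le1\}$ with this metric, for every $E$. By (2.1), the attached parts have $\sec\le0$ and strictly convex boundary.

Finally, $\varphi$ extends to $N$, vanishes exactly on $\bigcup X_E$, and has no other critical points. Hence $N\setminus\bigcup X_E\cong\partial N\times(0,1]$. The $X_E$ have codimension $12$, which gives the third assertion. $\square$

### 5.3 Closing the manifold

We use Riemannian hyperbolisation in the following form.

**Theorem 5.2 (Ontaneda, 2020).** *Let $(B,h)$ be a closed connected smooth Riemannian manifold of dimension at least $5$ that bounds a compact manifold and has $\operatorname{Wh}(\pi_1B)=0$. For arbitrarily large $t_1$, there is a compact smooth manifold of negative curvature whose boundary has a collar isometric to $[t_1,t_1+1)\times B$ with the metric $dt^2+e^{2t}h$.*

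This is the smoothing of a hyperbolisation with one cone point, which is carried out in the proof of Theorem A of that paper; see also the account in Belegradek (2013). In those papers a cusp is then attached along the collar. We attach a compact manifold instead.

Every finite group acts freely and isometrically on a flat torus (Auslander and Kuranishi, 1957). Adding circle factors, we obtain such an action of $G$ on $T^m$ for every large $m$. Put
$$P=(N\times T^m)/G.$$
Since $G$ fixes a point of $N$, there is an exact sequence
$$1\to\mathbb Z^m\to\pi_1P\to\pi_1N\rtimes G\to1.\tag{5.2}$$

**Proposition 5.3 (The closed manifold).** *There is a closed manifold $M$ of dimension $16+m$, with a $C^{3,1}$ metric of $\sec\le0$, whose fundamental group contains $\pi_1P$.*

*Proof.* The boundary $B=\partial P$ is connected, and $\pi_1B=\pi_1P$. This group is torsion-free and acts properly and cocompactly on the finite-dimensional CAT(0) space $\tilde P$. Such groups have trivial Whitehead group (Bartels and Lück, 2012).

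The distance $\delta$ to $B$ is smooth and concave near $B$. Choose a smooth, convex, non-increasing function $\eta(\delta)$ that vanishes outside this collar and equals $-\log\delta$ plus a constant near $0$. By (2.1), multiplying the metric by $e^{2\eta}$ preserves $\sec\le0$.

After a constant rescaling, and with $t=-\log\delta$, the end has the metric $dt^2+e^{2t}h_{e^{-t}}$. Here $h_\delta$ is a family of metrics on $B$ that is smooth up to $\delta=0$. Replace $h_{e^{-t}}$ by $h_{\chi(t-t_0)e^{-t}}$, with $\chi$ the cut-off used above. The curvatures on $t\ge t_0$ tend uniformly to $-1$ as $t_0\to\infty$, so we may fix $t_0$ for which they are negative.

The metric is now $dt^2+e^{2t}h_0$ for $t\ge t_0+2$. Cut it at some $t_1>t_0+2$ provided by Theorem 5.2, and attach the manifold given there. The result $M$ has $\sec\le0$. It contains a copy of $P$ with convex boundary, whose fundamental group therefore injects. $\square$

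## 6 Recovering the Configuration from the Fundamental Group

In this section, we show that a $C^4$ metric with $\sec\le0$ and the same fundamental group would contain the configuration excluded in Section 3.

### 6.1 Rigidity of the lattice

**Theorem 6.1 (Monod, 2006; in this form, Caprace and Monod, 2009).** *Let an irreducible uniform lattice in a product $G_1\times G_2$ of locally compact $\sigma$-compact groups act isometrically on a proper CAT(0) space with finite-dimensional Tits boundary and no Euclidean factor. If the action is minimal and fixes no point at infinity, it extends to a continuous isometric action of $G_1\times G_2$.*

For smooth metrics, the next lemma is due to Eberlein (1983). We include a proof that covers finite differentiability.

**Lemma 6.2.** *Let $\Gamma$ act properly and isometrically on a contractible $4$-manifold $X$ with a $C^4$ metric of $\sec\le0$. Then $X$ is a product of two planes of constant negative curvature.*

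*Proof.* The quotient is a $4$-manifold homotopy equivalent to $X_0$, so it is closed. Hence $X$ is a Hadamard manifold with a cocompact action. In particular, the action is minimal and the Tits boundary is finite-dimensional.

Suppose that $\Gamma$ fixes a point at infinity. A finite generating tuple then has bounded displacement along a ray. By cocompactness and properness, infinitely many elements of $\Gamma$ conjugate this tuple into one finite set. Two of the conjugates agree, so $\Gamma$ has non-trivial centre, which is false.

Suppose that $X=\mathbb R^k\times X'$, with Euclidean factor of dimension $k\ge1$. By Auslander's theorem (Raghunathan, 1972, Theorem 8.24), the closure of the image of $\Gamma$ in the Lie group $\mathrm O(k)\times\operatorname{Iso}(X')$ has solvable identity component. As $\Gamma$ has no non-trivial solvable normal subgroup, it embeds discretely in that group. It then acts properly on $X'$, which is impossible since $\dim X'<4$.

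By Theorem 6.1, the action extends to $\mathrm{SO}^\circ(2,1)^2$. The extended action is proper, since $\Gamma$ is uniform. A maximal compact subgroup fixes a point, whose orbit is closed and four-dimensional, and hence is all of $X$. Thus $X$ is $\mathbf H^2\times\mathbf H^2$ with an invariant metric. $\square$

### 6.2 Proof of Theorem 1.1

Let $M$ be given by Proposition 5.3. Suppose that a closed manifold $M'$ with $\pi_1M'\cong\pi_1M$ has a $C^4$ metric with $\sec\le0$. Both manifolds are aspherical, so $\dim M'=16+m$.

**Removing the torus.** By the flat torus theorem (Bridson and Haefliger, 1999, II.7.1), the minimal set of $\mathbb Z^m$ in $\tilde M'$ is a closed convex product $\bar Y\times\mathbb R^m$. The group $\pi_1P$ preserves this splitting, and $\mathbb Z^m$ acts trivially on $\bar Y$ and cocompactly on $\mathbb R^m$. By (5.2), the group $\pi_1N\rtimes G$ acts properly on $\bar Y$.

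The relative interior $Y$ of $\bar Y$ is a convex, totally geodesic submanifold (Cheeger and Gromoll, 1972, §1), of dimension at most $16$. At a boundary point of $\bar Y$, the directions towards $Y$ lie in an open half-space. The centre of mass of a $G$-orbit in $Y$ therefore lies in $Y$. This gives a $G$-fixed point $p\in Y$. Put $W=T_pY$.

The groups $\Gamma=\pi_1X_0$ and $\mathbb Z^4=\pi_1X_1$ inject into $\pi_1N$ by Proposition 5.1. Being torsion-free, they act freely on $Y$.

**The tangent representation.** Let $s'$ be $s$ or $\iota s$. Its fixed set in $X_0$ contains a closed totally geodesic hyperbolic surface through the base point. The fundamental group $\Gamma'\subset\Gamma$ of this surface commutes with $s'$, so it acts on $Y^{s'}$.

We claim that $\iota$ and $\omega$ both act non-trivially on $W^{s'}$. If one of them acted trivially, it would act trivially on $Y^{s'}$. Its commutator with any $\gamma\in\Gamma'$ would then be an element of $\Gamma$ with a fixed point, and hence trivial. But $\iota$ and $\omega$ each have $(o,o)$ as their only fixed point in $\mathbf H^2\times\mathbf H^2$. Thus $\gamma$ would fix $(o,o)$, forcing $\Gamma'=1$. This proves the claim.

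Let $W_\pm\subset W$ be the subspace on which $\iota=-1$ and $s=\pm1$. By the claim, both are non-zero. By Lemma 3.2, both have dimension at least $8$. Therefore
$$W=W_+\oplus W_-,\qquad W_+=W^s,\qquad W_-=W^{\iota s}.$$
By the claim and Lemma 3.2 again, both summands are standard. In particular, $Y^{H_0}$ and $Y^{H_1}$ are convex submanifolds of dimension $4$.

**The two planes.** The group $H_0$ acts trivially on $X_0$, so $\Gamma$ commutes with it and acts properly on $Y^{H_0}$. By Lemma 6.2, the manifold $Y^{H_0}$ is a symmetric space. Its totally geodesic surface $Y^{H_0}\cap Y^s$ therefore has constant curvature. This curvature is negative, since a closed hyperbolic surface group acts properly on the surface.

In the same way, $\mathbb Z^4$ acts properly on $Y^{H_1}$, and the quotient is closed. By the flat torus theorem, $Y^{H_1}$ is flat. So is the surface $Y^{H_1}\cap Y^s$.

**The contradiction.** A totally geodesic submanifold for a $C^4$ metric is of class $C^5$. Indeed, when it is written as a graph, its second derivatives are $C^3$ functions of its $1$-jet. Thus $Y^s$ has a $C^4$ metric, and its isometries are $C^5$ (Calabi and Hartman, 1970).

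Averaging a chart over $F$ gives a $C^5$ chart of $Y^s$ at $p$ in which $F$ acts by the standard representation $W_+$. In this chart the metric is $C^4$, is $F$-invariant, and has $\sec\le0$. The plane $S_0$ has constant negative curvature, and $S_1$ is flat. This contradicts Proposition 3.3. $\square$

**Remark (What remains open).** We have not tried to minimise the dimension. We also do not know whether $C^k$ and $C^\infty$ metrics of non-positive curvature give different classes of closed manifolds for some $k\ge4$.

## References

- Auslander, L. and Kuranishi, M. (1957). On the holonomy group of locally Euclidean spaces. *Ann. of Math.* 65.
- Ballmann, W., Gromov, M. and Schroeder, V. (1985). *Manifolds of Nonpositive Curvature*. Birkhäuser.
- Bartels, A. and Lück, W. (2012). The Borel conjecture for hyperbolic and CAT(0)-groups. *Ann. of Math.* 175.
- Belegradek, I. (2013). An assortment of negatively curved ends. *J. Topol. Anal.* 5. arXiv:1212.3828.
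- Berestovskii, V. N. and Nikolaev, I. G. (1993). Multidimensional generalized Riemannian spaces. In *Geometry IV*. Springer.
- Bishop, R. L. and O'Neill, B. (1969). Manifolds of negative curvature. *Trans. Amer. Math. Soc.* 145.
- Bridson, M. R. and Haefliger, A. (1999). *Metric Spaces of Non-Positive Curvature*. Springer.
- Calabi, E. and Hartman, P. (1970). On the smoothness of isometries. *Duke Math. J.* 37.
- Caprace, P.-E. and Monod, N. (2009). Isometry groups of non-positively curved spaces: structure theory. *J. Topol.* 2.
- Cheeger, J. and Gromoll, D. (1972). On the structure of complete manifolds of nonnegative curvature. *Ann. of Math.* 96.
- Cho, H., Lafont, J.-F., Miller, N. and Minemyer, B. (2026). Codimension two complements in hyperbolic products. arXiv:2611.30926.
- Davis, M. and Januszkiewicz, T. (1991). Hyperbolization of polyhedra. *J. Differential Geom.* 34.
- Davis, M., Januszkiewicz, T. and Lafont, J.-F. (2012). 4-dimensional locally CAT(0)-manifolds with no Riemannian smoothings. *Duke Math. J.* 161.
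- Eberlein, P. (1983). Rigidity of lattices of nonpositive curvature. *Ergodic Theory Dynam. Systems* 3.
- Gromov, M. (1978). Manifolds of negative curvature. *J. Differential Geom.* 13.
- Monod, N. (2006). Superrigidity for irreducible lattices and geometric splitting. *J. Amer. Math. Soc.* 19.
- Ontaneda, P. (2020). Riemannian hyperbolization. *Publ. Math. IHÉS* 131. arXiv:1406.1730.
- Raghunathan, M. S. (1972). *Discrete Subgroups of Lie Groups*. Springer.
- Stadler, S. (2015). An obstruction to the smoothability of singular nonpositively curved metrics on 4-manifolds by patterns of incompressible tori. *Geom. Funct. Anal.* 25.
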